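\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theoremintro}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Problem}[Theorem]{Problem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\calT}{\mathcal T}
\newcommand{\calR}{\mathcal R}
\newcommand{\calC}{\mathcal C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Every integer greater than three is the Tarski number of a group}
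\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 43A07, 20F65; Secondary 16N40, 20E22, 20F50}
\keywords{Tarski number, paradoxical decomposition, Golod-Shafarevich algebra, wreath product, property $(T)$}

\begin{abstract}
We prove that every integer $n\geq 4$ is the Tarski number of a finitely generated group. The values previously known to occur were $4$, $5$ and $6$. For $n\geq 6$ our examples are residually finite torsion groups with Kazhdan's property $(T)$. We also find the least Tarski number of a group whose $m$-generated subgroups are all finite, and show that the bound of Ershov, Golan and Sapir for subgroups of finite index is asymptotically sharp. The main tool is an isoperimetric inequality for a suitable module over a graded Golod-Shafarevich algebra.
\end{abstract}
\maketitle

\section{Introduction}

We begin with the invariant studied in this paper.

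\begin{Definition}\label{def:pd}
A \emph{paradoxical decomposition} of a group $G$ with $k+l$ pieces consists of pairwise disjoint sets $P_1,\ldots,P_k,Q_1,\ldots,Q_l\subseteq G$ together with $g_1,\ldots,g_k,h_1,\ldots,h_l\in G$ satisfying
$$P_1g_1\cup\dots\cup P_kg_k=G=Q_1h_1\cup\dots\cup Q_lh_l.$$
The \emph{Tarski number} $\calT(G)$ is the least number of pieces in such a decomposition. If there is none, we put $\calT(G)=\infty$.
\end{Definition}

By Tarski's theorem, $\calT(G)$ is finite exactly when $G$ is non-amenable. One always has $\calT(G)\geq 4$, and J\'onsson and Dekker showed that equality characterizes the groups with a free subgroup of rank $2$ (see \cite{Wa}). Ceccherini-Silberstein, Grigorchuk and de la Harpe \cite{CSGH} asked which integers are Tarski numbers of groups. They proved that $\calT(G)\geq 6$ whenever $G$ is torsion.

The strongest results on this question are due to Ershov, Golan and Sapir. As in their paper, we write $G\in\Fin_m$ if any $m$ elements of $G$ generate a finite subgroup.

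\begin{Theorem}[\cite{EGS}; for the value $5$ see also \cite{Gi1}]\label{t:egs}\leavevmode
\begin{itemize}
\item[(i)] Both $5$ and $6$ are Tarski numbers of finitely generated groups.
\item[(ii)] Infinite $2$-generated groups with property $(T)$ have unbounded Tarski numbers.
\item[(iii)] If $n$ is large enough, then $[n,2n]$ contains the Tarski number of a group.
\item[(iv)] If $G\in\Fin_m$, then $\calT(G)\geq 2m+4$.
\item[(v)] If $H$ has index $q$ in $G$, then $\calT(H)-2\leq q(\calT(G)-2)$.
\end{itemize}
\end{Theorem}

Golan \cite{Gi2} realized every integer $n\geq 4$ as the Tarski number of an \emph{action} of a free group. For groups themselves, as far as we know, no particular integer $n\geq 7$ had been shown to occur. For free Burnside groups \cite{CSGH} and groups of piecewise projective homeomorphisms \cite{Lo}, for instance, the results we are aware of are estimates.

\subsection{The set of Tarski numbers}

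Our main result answers the question from \cite{CSGH}.

\begin{Theoremintro}\label{t:main}
For every integer $n\geq 6$ there is a residually finite torsion group $G$ with property $(T)$ such that $\calT(G)=n$.

Consequently, the Tarski numbers of finitely generated non-amenable groups are precisely the integers $n\geq 4$, and those of non-amenable torsion groups are precisely the integers $n\geq 6$.
\end{Theoremintro}

\subsection{Wreath products and subgroups of finite index}

The groups in Theorem~\ref{t:main} are wreath products $N\wr C_q=N^q\rtimes C_q$, where $C_q$ is cyclic of order $q$.

\begin{Theoremintro}\label{t:wreath}
For every $m\geq 1$ and every prime $p$ there is a residually-$p$ group $N\in\Fin_m$ with property $(T)$ for which the following hold.
\begin{itemize}
\item[(a)] $\calT(N^k)=2m+4$ for all $k\geq 1$.
\item[(b)] If $m=(s-2)q$ with $s\geq 3$ and $1\leq q\leq 2s-2$, then $\calT(N\wr C_q)=2s$.
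\item[(c)] If $m=(s-2)q$ with $s\geq 3$ and $q=2s-1$, then $\calT(N\wr C_q)=2s+1$.
\end{itemize}
\end{Theoremintro}

For example, when $m=5$ the group $N\wr C_5$ has Tarski number $7$.

Theorem~\ref{t:wreath} also settles several questions raised in \cite{EGS}. The \emph{Tarski half number} of $G$, introduced there, is the least value of $\min\{k,l\}$ in Definition~\ref{def:pd}.

\begin{Corollary}\label{c:main}\leavevmode
\begin{itemize}
\item[(i)] For every $m\geq 1$, the least Tarski number of a group in $\Fin_m$ is $2m+4$.
\item[(ii)] Every integer $\geq 2$ is the Tarski half number of a group.
\item[(iii)] For every $q\geq 1$, the supremum of $\frac{\calT(H)-2}{\calT(G)-2}$ over non-amenable groups $G$ and subgroups $H$ of index $q$ equals $q$.
\item[(iv)] For every $n\geq 6$ there are two quasi-isometric finitely generated groups exactly one of which has Tarski number $n$.
\end{itemize}
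\end{Corollary}

Parts (i) and (ii) answer questions from \cite[\S~5.3]{EGS}, where (i) was obtained for $m=1$. Part (iii) answers a question in the remarks after \cite[Theorem~1]{EGS}. The conclusion of (iv) was shown in \cite{EGS} to hold for some unspecified $n$.

\subsection{An isoperimetric inequality}

The exact upper bounds in \cite{EGS} come from cost and random forests. Ours come from the following statement about algebras. If $V$ is a subspace of a right module, we write $VX=\sum_{x\in X}Vx$.

\begin{Theoremintro}\label{t:iso}
Let $\F$ be a finite field and $X$ a set of $d$ letters. Let $R=\F\la X\ra/(\calR)$, where $\calR$ is a set of homogeneous elements of positive degree in the free associative algebra $\F\la X\ra$. Let $0<t\leq 1$, and suppose that $r=\sum_{\rho\in\calR}t^{\deg\rho}$ is finite. Then there is a non-zero graded right $R$-module $M=\bigoplus_{j\geq 0}M_j$ such that
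\begin{equation}\label{eq:iso}
\dim\big((V+VX)/V\big)\geq\Big(d-\frac{1+r}{t}\Big)\dim V
\end{equation}
for every finite-dimensional graded subspace $V$ of $M$.
\end{Theoremintro}

The constant in \eqref{eq:iso} is positive precisely when the Golod-Shafarevich condition $1-dt+r<0$ holds. Its value matters here: making all $m$-generated subalgebras of the augmentation ideal nilpotent lowers it only to $d-m-1$.

\begin{Remark}
The algebras we use are a matrix version of Golod's construction \cite{Go} (see also \cite{Er2}), and property $(T)$ comes from a theorem of Ershov and Jaikin-Zapirain \cite{EJ}. Golod-Shafarevich groups were proved non-amenable by Ershov \cite{Er1}, by means of Kazhdan quotients; we do not use that result. The proof of Theorem~\ref{t:iso} was suggested by Miller's weight argument for avoiding forbidden words \cite{Mi}, which corresponds to monomial relations, and it uses a stability condition in the style of King \cite{Ki}. Bartholdi \cite{Ba} has shown that amenability passes from a group to its non-zero modules, and from a group algebra to the associated graded algebra. In \S~\ref{sec:upper} we make similar passages for Hall's condition, with direct proofs.
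\end{Remark}

\medskip
{\bf Organization.} In \S~\ref{sec:prelim} we express Tarski numbers through Hall's condition and observe that in a group this condition is always strict. The lower bounds in Theorem~\ref{t:wreath} are obtained in \S~\ref{sec:lower}. Theorem~\ref{t:iso} and the construction of $N$ occupy \S~\ref{sec:GS}. In \S~\ref{sec:upper} we establish the upper bounds, deduce the remaining results, and list two open problems.

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, groups and algebras act on the right.

\begin{Definition}
Let $\Omega$ be a non-empty $G$-set. A pair $(S_1,S_2)$ of finite subsets of $G$ is a \emph{Hall pair for $\Omega$} if
\begin{equation}\label{eq:hall}
|A_1S_1\cup A_2S_2|\geq |A_1|+|A_2|
\end{equation}
for all finite $A_1,A_2\subseteq\Omega$. A \emph{Hall pair for $G$} is a Hall pair for the action of $G$ on itself by right multiplication.
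\end{Definition}

By Hall's marriage theorem for families of finite sets, $(S_1,S_2)$ is a Hall pair for $\Omega$ if and only if there is an injective map
$$\varphi\colon\Omega\times\{1,2\}\to\Omega\quad\text{with}\quad\varphi(\omega,i)\in\omega S_i\ \text{ for all }\omega,i.$$
We call such a map a \emph{matching}. The following lemma is standard; compare \cite[\S~2]{EGS}.

\begin{Lemma}\label{l:hall}\leavevmode
\begin{itemize}
\item[(a)] $\calT(G)$ is the minimum of $|S_1|+|S_2|$ over all Hall pairs for $G$. Likewise, the Tarski half number is the minimum of $\min\{|S_1|,|S_2|\}$.
\item[(b)] A Hall pair for a non-empty $G$-set is a Hall pair for $G$.
\item[(c)] A Hall pair for a subgroup of $G$ is a Hall pair for $G$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Given a decomposition as in Definition~\ref{def:pd}, let $S_1=\{g_j^{-1}\}$ and $S_2=\{h_j^{-1}\}$. Put $\varphi(g,1)=gg_j^{-1}\in P_j$, where $j$ is least with $g\in P_jg_j$, and define $\varphi(g,2)$ similarly. As the pieces are disjoint, $\varphi$ is a matching. Conversely, let $\varphi$ be a matching. The sets $P_{i,x}=\{gx:\varphi(g,i)=gx\}$, for $i\in\{1,2\}$ and $x\in S_i$, are pairwise disjoint, and $G=\bigcup_{x\in S_i}P_{i,x}x^{-1}$ for each $i$.

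(b) Write a matching for $\Omega$ as $(\omega,i)\mapsto\omega\sigma(\omega,i)$ with $\sigma(\omega,i)\in S_i$. Fix $\omega_0\in\Omega$ and put $\varphi(g,i)=g\sigma(\omega_0g,i)$. If $\varphi(g,i)=\varphi(g',i')$, then applying both sides to $\omega_0$ gives $(\omega_0g,i)=(\omega_0g',i')$. The two values of $\sigma$ therefore agree, and $g=g'$.

(c) Split $A_1$ and $A_2$ along the left cosets of the subgroup and add the resulting inequalities.
\end{proof}

\begin{Lemma}\label{l:strict}
Let $(S_1,S_2)$ be a Hall pair for $G$. If the finite sets $A_1,A_2\subseteq G$ are not both empty, then the inequality \eqref{eq:hall} is strict.
\end{Lemma}

\begin{proof}
Let $\varphi$ be a matching, and suppose that $B=A_1S_1\cup A_2S_2$ has exactly $|A_1|+|A_2|$ elements. Then for every $g\in G$ the map $\varphi$ sends $(gA_1\times\{1\})\cup(gA_2\times\{2\})$ onto $gB$.

Fix $i$ and let $x=\varphi(1,i)$. For $b\in B$ and $g=xb^{-1}$ we have $x\in gB$. Since $\varphi$ is injective, it follows that $1\in gA_i$, that is, $bx^{-1}\in A_i$. Hence $|A_i|\geq|B|=|A_1|+|A_2|$ for both values of $i$, and so $A_1=A_2=\emptyset$.
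\end{proof}

\section{Lower bounds on Tarski numbers}\label{sec:lower}

Part (a) of the next proposition is essentially Theorem~\ref{t:egs}(iv) combined with the Schreier formula. Part (b) is responsible for the odd values in Theorem~\ref{t:main}.

\begin{Proposition}\label{p:lower}
Let $s\geq 3$ and $q\geq 1$. Suppose that $G$ has a normal subgroup $K$ of index $q$ with $K\in\Fin_{(s-2)q}$.
\begin{itemize}
\item[(a)] Every Hall pair $(S_1,S_2)$ for $G$ satisfies $|S_1|,|S_2|\geq s$. In particular, $\calT(G)\geq 2s$.
\item[(b)] If $q\geq 2s-1$, then $\calT(G)\geq 2s+1$.
\end{itemize}
\end{Proposition}

\begin{proof}
(a) Replacing $S_i$ by a left translate preserves \eqref{eq:hall}, so we may assume that $1\in S_i$. Suppose that $|S_i|\leq s-1$. Then $H=\la S_i\ra$ is generated by $s-2$ elements. By the Schreier formula, $H\cap K$ is generated by $(s-3)q+1\leq(s-2)q$ elements, so $H$ is finite. Taking $A_i=H$ and $A_{3-i}=\emptyset$ contradicts Lemma~\ref{l:strict}.

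(b) By (a), it suffices to rule out a Hall pair with $|S_1|=|S_2|=s$. Given such a pair, let $\Gamma$ be the bipartite graph with left vertices $G\times\{1,2\}$, right vertices $G$, and an edge from $(g,i)$ to $gx$ for each $x\in S_i$. The group $K$ acts freely on $\Gamma$ by left multiplication. Put $Q=G/K$. The quotient graph $\overline\Gamma=K\backslash\Gamma$, in which multiple edges are retained, has left vertices $Q\times\{1,2\}$ and right vertices $Q$. All its left vertices have degree $s$, and $\Gamma\to\overline\Gamma$ is a covering.

For a set $\Lambda$ of left vertices of $\overline\Gamma$, let $\partial\Lambda$ be its set of neighbors. The right vertex $1\in Q$ has at most $2s$ neighbors. Hence the set $\Lambda_0$ of left vertices not adjacent to it satisfies
$$|\Lambda_0|\geq 2q-2s\geq q-1\geq|\partial\Lambda_0|.$$
Choose a minimal non-empty $\Lambda\subseteq\Lambda_0$ with $|\partial\Lambda|\leq|\Lambda|$. Let $\Delta$ be the subgraph consisting of $\Lambda$, $\partial\Lambda$ and all edges at $\Lambda$. Then $\Delta$ is connected, since otherwise one of its components would contradict minimality. Also $|\partial\Lambda|=|\Lambda|$, since otherwise $|\Lambda|\geq2$ and we could delete a vertex from $\Lambda$. In particular $|\Lambda|\leq q-1$, so the free group $\pi_1(\Delta)$ has rank
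$$s|\Lambda|-2|\Lambda|+1\leq(s-2)(q-1)+1\leq(s-2)q.$$

Let $\widetilde\Delta$ be a connected component of the preimage of $\Delta$ in $\Gamma$. It is a regular covering of $\Delta$ whose deck group is the stabilizer of $\widetilde\Delta$ in $K$. This group is a quotient of $\pi_1(\Delta)$, hence finite by the assumption on $K$. Thus $\widetilde\Delta$ is finite and has equally many left and right vertices. It also contains every edge of $\Gamma$ at each of its left vertices. Writing its set of left vertices as $(A_1\times\{1\})\cup(A_2\times\{2\})$, we obtain equality in \eqref{eq:hall}, contrary to Lemma~\ref{l:strict}.
\end{proof}

\section{Modules over Golod-Shafarevich algebras}\label{sec:GS}

\subsection{Proof of Theorem~\ref{t:iso}}

We keep the notation of the theorem, write $X=\{x_1,\ldots,x_d\}$, and put $\delta=dt-1-r$. The constant in \eqref{eq:iso} is then $\delta/t$.

Fix an integer $\ell\geq 1$. By an \emph{$\ell$-module} we mean a finite-dimensional graded $R$-module $L=L_0\oplus\dots\oplus L_\ell$. All submodules in this subsection are graded, and $L_{\geq j}=\bigoplus_{i\geq j}L_i$. Real numbers $\alpha_0,\ldots,\alpha_\ell$ determine a function
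$$\psi(L)=\sum_{j=0}^{\ell}\alpha_j\dim L_j$$
on $\ell$-modules, which is additive on short exact sequences.

\begin{Lemma}\label{l:psi}
The numbers $\alpha_j$ can be chosen so that the following hold.
\begin{itemize}
\item[(i)] If $L$ is generated by homogeneous elements of degrees $j_1,\ldots,j_k$, then $\psi(L)\leq t^{j_1}+\dots+t^{j_k}$.
\item[(ii)] Some $\ell$-module $L$ generated by $L_0$ has $\psi(L)>0$.
\item[(iii)] $\alpha_j\leq-\delta t^j$ for $0\leq j<\ell$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\calC_j$ be the class of non-zero $\ell$-modules $L$ generated by $L_j$. It contains the one-dimensional module in degree $j$, and its members satisfy $\dim L_i\leq d^{\,i-j}\dim L_j$ for $i\geq j$. We can therefore define real numbers $\alpha_\ell,\alpha_{\ell-1},\ldots,\alpha_0$ successively by
$$\alpha_j=t^j-\sup_{L\in\calC_j}\frac{\sum_{i>j}\alpha_i\dim L_i}{\dim L_j}.$$
With this choice,
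\begin{equation}\label{eq:sup}
\sup_{L\in\calC_j}\frac{\psi(L)}{\dim L_j}=t^j\qquad(0\leq j\leq\ell).
\end{equation}
The case $j=0$ gives (ii). By \eqref{eq:sup}, a module generated by one element of degree $j$ has $\psi\leq t^j$. Adjoining the generators one at a time and using additivity, we obtain (i).

To prove (iii), take any $L'\in\calC_{j+1}$ and let $e=\dim L'_{j+1}$. Let $U$ be a copy of the vector space $L'_{j+1}$ placed in degree $j$. Make $\widetilde L=U\oplus(L')^d$ a graded $\F\la X\ra$-module by letting $x_i$ map $U$ identically onto the degree $j+1$ component of the $i$-th copy of $L'$. Then $U$ generates $\widetilde L$.

Let $J$ be the submodule generated by the elements $u\rho$, where $u$ runs over a basis of $U$ and $\rho\in\calR$. Only finitely many of these are non-zero, and all of them lie in $(L')^d$. So $J$ is an $\ell$-module, and $\psi(J)\leq et^jr$ by (i). Every $\rho\in\calR$ annihilates $(L')^d$ and maps $U$ into $J$. Hence $L=\widetilde L/J$ is an $R$-module. It belongs to $\calC_j$ and has $\dim L_j=e$, so \eqref{eq:sup} gives
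$$et^j\geq\psi(L)=e\alpha_j+d\,\psi(L')-\psi(J)\geq e\alpha_j+d\,\psi(L')-et^jr.$$
Divide by $e$ and take the supremum over $L'\in\calC_{j+1}$. Using \eqref{eq:sup} once more, we get $t^j\geq\alpha_j+dt^{j+1}-t^jr$, which is (iii).
\end{proof}

\begin{Lemma}\label{l:finite}
There is an $\ell$-module $L$ with $L_0\neq0$ such that \eqref{eq:iso} holds for every graded subspace $V\subseteq L_0\oplus\dots\oplus L_{\ell-1}$.
\end{Lemma}

\begin{proof}
Take $\psi$ from Lemma~\ref{l:psi}. Among the $\ell$-modules generated in degree $0$ on which $\psi$ is positive, choose $L$ of least dimension. If $L'$ is a non-zero submodule of $L$, then $\psi(L/L')\leq0$ by minimality, so $\psi(L')>0$. Thus $\psi$ is non-negative on all submodules of $L$.

For a subspace $W\subseteq L_j$ define
$$f_j(W)=t^{-j}\min\{\psi(L'): L'\text{ is a submodule with }W\subseteq L'\subseteq L_{\geq j}\}.$$
Then $f_j\geq0$ and $f_j(0)=0$. For subspaces $W,W'\subseteq L_j$ we claim that
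\begin{align}
f_j(W')&\leq f_j(W)+\dim\big((W+W')/W\big),\label{eq:lip}\\
f_j(W)+\delta\dim W&\leq t\,f_{j+1}(WX)\qquad\text{if }j<\ell.\label{eq:step}
\end{align}
For \eqref{eq:lip}, let $L'$ attain the minimum defining $f_j(W)$. The module $(L'+W'R)/L'$ is generated by at most $\dim((W+W')/W)$ elements of degree $j$. By Lemma~\ref{l:psi}(i),
$$\psi(L'+W'R)\leq\psi(L')+t^j\dim\big((W+W')/W\big),$$
and \eqref{eq:lip} follows. For \eqref{eq:step}, let $L'$ attain the minimum defining $f_{j+1}(WX)$. Then $W\oplus L'$ is a submodule of $L_{\geq j}$, and Lemma~\ref{l:psi}(iii) gives
$$t^jf_j(W)\leq\alpha_j\dim W+\psi(L')\leq-\delta t^j\dim W+t^{j+1}f_{j+1}(WX).$$

Now let $V=\bigoplus_jV_j$ be a graded subspace with $V_\ell=0$. For $0\leq j<\ell$, inequalities \eqref{eq:step} and \eqref{eq:lip} yield
$$f_j(V_j)+\delta\dim V_j\leq t\,f_{j+1}(V_{j+1})+t\dim\big((V_{j+1}+V_jX)/V_{j+1}\big).$$
Sum over $j$. Since $t\leq1$, $f_j\geq0$ and $f_\ell(V_\ell)=0$, the sum of the terms involving $f$ is at least as large on the left as on the right. Therefore $\delta\dim V\leq t\dim((V+VX)/V)$.
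\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:iso}]
For each $\ell$, take $L$ from Lemma~\ref{l:finite} and let $J^{(\ell)}\subseteq R$ be the annihilator of a non-zero vector in $L_0$. This is a proper graded right ideal, and $R/J^{(\ell)}$ embeds in $L$ as a graded module.

Each homogeneous component $R_j$ is a finite set. By a diagonal argument there is a sequence of values $\ell\to\infty$ along which, for every $j$, the subspace $J^{(\ell)}\cap R_j$ is eventually equal to a fixed subspace $J_j$. Then $J=\bigoplus_jJ_j$ is a proper graded right ideal. Put $M=R/J$. For every $k$ there is $\ell\geq k$ such that $M$ and $R/J^{(\ell)}$ agree in degrees $\leq k$. Hence \eqref{eq:iso} holds for all graded subspaces of $M$ lying in degrees $<k$. As $k$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Construction of the group $N$}\label{sec:N}

Fix $m\geq1$ and a prime $p$. From now on $\F=\F_p$ and $X$ is a set of $d=7m$ letters. For a graded algebra $R$ we write $R_+=\bigoplus_{j>0}R_j$.

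\begin{Proposition}\label{p:golod}
There are a graded quotient $R$ of $\F\la X\ra$ and a non-zero graded $R$-module $M=\bigoplus_{j\geq0}M_j$ with the following properties.
\begin{itemize}
\item[(i)] Any $m$ elements of $\Mat_3(R_+)$ generate a nilpotent (non-unital) subalgebra.
\item[(ii)] For every finite-dimensional graded subspace $Z\subseteq M$, the map
$$Z^X\to M/Z,\qquad(y_x)_{x\in X}\mapsto\sum_{x\in X}y_xx+Z$$
has kernel of dimension at most $(m+1)\dim Z$.
\end{itemize}
\end{Proposition}

\begin{proof}
Choose $t$ with $\frac1{m+1}<t<\frac1m$. Enumerate the countably many $m$-tuples of elements of $\Mat_3(\F\la X\ra_+)$. Since $mt<1<(m+1)t$, there are positive integers $k_1,k_2,\ldots$ with
$$\sum_{i\geq1}\frac{9(mt)^{k_i}}{1-t}\leq(m+1)t-1.$$
For each $i$, form the $m^{k_i}$ products of length $k_i$ in the members of the $i$-th tuple. Let $\calR$ consist of the non-zero homogeneous components of all entries of all these products, and let $R=\F\la X\ra/(\calR)$. Then (i) holds.

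The $i$-th tuple contributes no relations of degree less than $k_i$, and at most $9m^{k_i}$ relations of any other degree. Hence $r=\sum_{\rho\in\calR}t^{\deg\rho}\leq(m+1)t-1$, that is, $(1+r)/t\leq m+1$. Let $M$ be the module given by Theorem~\ref{t:iso}. The map in (ii) has domain of dimension $d\dim Z$, and its image $(Z+ZX)/Z$ has dimension at least $(d-m-1)\dim Z$. This proves (ii).
\end{proof}

We fix these $R$ and $M$. Let $\EL_3(R)$ be the subgroup of $\GL_3(R)$ generated by the elementary matrices $e_{ij}(y)$, where $i\neq j$ and $y\in R$. We need the following result of Ershov and Jaikin-Zapirain.

\begin{Theorem}[{\cite[Theorem~1.1]{EJ}}]\label{t:EJ}
For every finitely generated associative ring $A$ with $1$ and every $k\geq3$, the group $\EL_k(A)$ has property $(T)$.
\end{Theorem}

We will also use the standard facts that discrete groups with property $(T)$ are finitely generated, and that $(T)$ passes to finite direct products and to subgroups and overgroups of finite index \cite{BHV}. Define
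$$N=\EL_3(R)\cap\big(1+\Mat_3(R_+)\big).$$

\begin{Lemma}\label{l:N}
The group $N$ is residually-$p$, lies in $\Fin_m$ and has property $(T)$. It contains $\diag(1+x,(1+x)^{-1},1)$ for every $x\in X$.
\end{Lemma}

\begin{proof}
As the kernel of the reduction map $\EL_3(R)\to\GL_3(\F)$, the group $N$ has finite index in $\EL_3(R)$. So it has property $(T)$ by Theorem~\ref{t:EJ}. The reductions modulo the ideals $R_{\geq j}$ map $N$ to finite $p$-groups and separate its elements.

Let $1+b_1,\ldots,1+b_m\in N$. By Proposition~\ref{p:golod}(i), the $b_i$ generate a nilpotent, hence finite, algebra $B$. The given elements lie in the finite group $1+B$. Thus $N\in\Fin_m$.

Finally, each $x\in X$ is nilpotent in $R$, so $1+x$ is a unit. For every unit $y$ we have Whitehead's identity $\diag(y,y^{-1},1)=w(y)w(-1)$, where $w(y)=e_{12}(y)e_{21}(-y^{-1})e_{12}(y)$.
\end{proof}

\section{Upper bounds on Tarski numbers}\label{sec:upper}

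We keep the notation of \S~\ref{sec:N}. The first two subsections prove the following statement.

\begin{Proposition}\label{p:upper}
Suppose that $m=(s-2)q$, where $s\geq3$ and $q\geq1$. Let $s'\in\{s,s+1\}$, and assume that $q\leq s+s'-2$. Then $N\wr C_q$ has a Hall pair $(S_1,S_2)$ with $|S_1|\leq s$ and $|S_2|\leq s'$.
\end{Proposition}

\subsection{A linear version of Hall's condition}

Identify $C_q$ with $\Z/q\Z$, and consider the intervals of integers
$$I_1=\{2-s,\ldots,0,1\},\qquad I_2=\{0,1,\ldots,s'-1\}.$$
They have $s$ and $s'$ elements, and both contain $0$ and $1$. Their union consists of $s+s'-2\geq q$ consecutive integers, so it maps onto $C_q$.

Let $E$ be the set of triples $e=(i,u,j)$ with $i\in\{1,2\}$, $u\in C_q$ and $j\in I_i$. We regard $e$ as an edge from $(i,u)$ to the point $e^+=u+j$ of $C_q$. Since
$$|E|\leq(2s+1)q=2m+5q\leq7m,$$
we can choose distinct letters $x_e\in X$ for $e\in E$. Let $D$ be the subgroup of $N$ generated by the matrices
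$$h_e=\diag(1+x_e,(1+x_e)^{-1},1),\qquad e\in E.$$
Taking the upper left entry is a homomorphism $D\to R^\times$. It makes $M$ an $\F D$-module on which $h_e$ acts as $1+x_e$.

\begin{Definition}
A \emph{configuration} in an $\F D$-module $W$ is a family of finite-dimensional subspaces $A_{i,u}$ and $B_w$ of $W$ (where $i\in\{1,2\}$ and $u,w\in C_q$) such that
$$A_{i,u}h_e\subseteq B_{e^+}\quad\text{for all }e=(i,u,j)\in E.$$
We call $W$ \emph{expanding} if $\sum_{i,u}\dim A_{i,u}\leq\sum_w\dim B_w$ for every configuration in $W$.
\end{Definition}

\begin{Lemma}\label{l:linear}
The module $M$ is expanding.
\end{Lemma}

\begin{proof}
For a finite-dimensional subspace $A\subseteq M$, let $\gr A$ be the graded subspace whose component of degree $\nu$ is the projection of $A\cap M_{\geq\nu}$ to $M_\nu$. Then $\dim\gr A=\dim A$.

Consider a configuration in $M$. Multiplication by $1+x_e$ does not change the lowest non-zero homogeneous component of a vector. Hence
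\begin{equation}\label{eq:gr}
\gr A_{i,u}\subseteq\gr B_{u+j}\quad\text{for all }j\in I_i.
\end{equation}
Define graded subspaces
$$V=\sum_w\gr B_w,\qquad Z=\bigcap_w\gr B_w,\qquad A'_{i,u}=Z\cap\gr A_{i,u},$$
and let $\bar A_{i,u}$ and $\bar B_w$ be the images of $\gr A_{i,u}$ and $\gr B_w$ in $V/Z$. Note that $\bigcap_w\bar B_w=0$. Put
$$z=\dim Z,\quad a'=\sum_{i,u}\dim A'_{i,u},\quad\bar a=\sum_{i,u}\dim\bar A_{i,u},\quad\bar b=\sum_w\dim\bar B_w.$$
Then $\sum\dim A_{i,u}=a'+\bar a$ and $\sum\dim B_w=qz+\bar b$. So we must show that $a'-qz\leq\bar b-\bar a$. We compare both sides with $\dim V/Z$.

\smallskip
\emph{Step 1: $\dim V/Z\leq\bar b-\bar a$.}
Since $0,1\in I_1\cap I_2$, \eqref{eq:gr} shows that $\bar A_{1,u}$ and $\bar A_{2,u}$ both lie in $\bar B_u\cap\bar B_{u+1}$. Since $I_1\cup I_2$ maps onto $C_q$, it also shows that $\bar A_{1,u}\cap\bar A_{2,u}\subseteq\bigcap_w\bar B_w=0$. Therefore
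$$\bar a\leq\sum_u\dim(\bar B_u\cap\bar B_{u+1}).$$
Consider the linear maps
$$\bigoplus_u(\bar B_u\cap\bar B_{u+1})\longrightarrow\bigoplus_w\bar B_w\longrightarrow V/Z,$$
where the first is $(y_u)_u\mapsto(y_w-y_{w-1})_w$ and the second is summation. Their composition is zero, and the second is surjective. The first is injective, because an element of its kernel is a constant family with value in $\bigcap_w\bar B_w=0$. Comparing dimensions proves Step~1.

\smallskip
\emph{Step 2: $(s-1)(a'-qz)\leq\dim V/Z$.}
Let $Y\subseteq Z^E$ be the graded subspace of all families $(y_e)$ with $y_{(i,u,j)}\in A'_{i,u}$ that satisfy
\begin{align}
\sum_{j\in I_i}y_{(i,u,j)}&=0\quad\text{for all }i,u,\label{eq:left}\\
\sum_{e^+=w}y_e&=0\quad\text{for all }w.\label{eq:right}
\end{align}
The solutions of \eqref{eq:left} form a space of dimension $\sum_{i,u}(|I_i|-1)\dim A'_{i,u}\geq(s-1)a'$. On this space the $q$ left-hand sides of \eqref{eq:right} take values in $Z$ and add up to zero. Thus
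\begin{equation}\label{eq:Ylow}
\dim Y\geq(s-1)a'-(q-1)z.
\end{equation}

We claim that $\sum_ey_ex_e\in V$ for every $(y_e)\in Y$. We may assume that all $y_e$ lie in $M_\nu$ for one $\nu$. For $e=(i,u,j)$ with $j\neq0$, choose $\tilde y_e\in A_{i,u}\cap M_{\geq\nu}$ whose component of degree $\nu$ is $y_e$. Then put
$$\tilde y_{(i,u,0)}=-\sum_{j\in I_i\setminus\{0\}}\tilde y_{(i,u,j)}\in A_{i,u}\cap M_{\geq\nu}.$$
By \eqref{eq:left}, the component of degree $\nu$ of this vector is $y_{(i,u,0)}$. By construction $\sum_e\tilde y_e=0$. For each $w$, the vector
$$b_w=\sum_{e^+=w}\tilde y_e(1+x_e)$$
lies in $B_w$, and by \eqref{eq:right} it lies in $M_{\geq\nu+1}$. Its component of degree $\nu+1$ therefore belongs to $\gr B_w\subseteq V$. On the other hand, $\sum_wb_w=\sum_e\tilde y_ex_e$, and the component of degree $\nu+1$ of this sum is $\sum_ey_ex_e$. This proves the claim.

We obtain a linear map $Y\to V/Z$, $(y_e)\mapsto\sum_ey_ex_e+Z$. As the letters $x_e$ are distinct, it is a restriction of the map in Proposition~\ref{p:golod}(ii). Hence
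\begin{equation}\label{eq:Yup}
\dim Y\leq(m+1)z+\dim V/Z.
\end{equation}
Since $(q-1)+(m+1)=(s-1)q$, inequalities \eqref{eq:Ylow} and \eqref{eq:Yup} give Step~2.

\smallskip
Together the two steps yield
$$a'-qz\leq\frac{\dim V/Z}{s-1}\leq\dim V/Z\leq\bar b-\bar a,$$
as required.
\end{proof}

\subsection{From modules to groups}

\begin{Lemma}\label{l:sets}
Let $F_{i,u}$ and $F'_w$ be finite subsets of $D$ such that $F_{i,u}h_e\subseteq F'_{e^+}$ for all $e=(i,u,j)\in E$. Then $\sum_{i,u}|F_{i,u}|\leq\sum_w|F'_w|$.
\end{Lemma}

\begin{proof}
First note that if a submodule $W'\subseteq W$ and the quotient $W/W'$ are expanding, then so is $W$. Indeed, a configuration in $W$ gives one in $W'$ by intersection and one in $W/W'$ by projection, and the two resulting inequalities add up to the desired one.

Let $F$ be the union of all the given sets. As $D$ is residually-$p$, there is a homomorphism $\pi$ from $D$ to a finite $p$-group $Q$ which is injective on $F$. Let $D$ act diagonally on $W=M\otimes_\F\F Q$. All composition factors of the regular module $\F Q$ are trivial. So $W$ has a finite series of submodules with factors isomorphic to $M$. By Lemma~\ref{l:linear} and the preceding paragraph, $W$ is expanding.

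Choose $0\neq v\in M$ and put $\iota(g)=vg\otimes\pi(g)$ for $g\in D$. Then $\iota(gh)=\iota(g)h$. The vectors $\iota(g)$, $g\in F$, are linearly independent, because the $vg$ are non-zero and the $\pi(g)$ are distinct. Thus the spans of the sets $\iota(F_{i,u})$ and $\iota(F'_w)$ form a configuration in $W$ whose members have dimensions $|F_{i,u}|$ and $|F'_w|$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
View $D\wr C_q$ as the group of permutations of $\Omega=D\times C_q$ of the form $(g,u)\mapsto(gf(u),u+j)$, where $f\colon C_q\to D$ and $j\in C_q$. For $i\in\{1,2\}$ and $j\in I_i$ define $g_{i,j}\in D\wr C_q$ by
$$(g,u)\,g_{i,j}=(gh_{(i,u,j)},\,u+j),$$
and let $S_i=\{g_{i,j}:j\in I_i\}$. Given finite sets $A_1,A_2\subseteq\Omega$, write
$$A_i=\bigsqcup_uF_{i,u}\times\{u\},\qquad A_1S_1\cup A_2S_2=\bigsqcup_wF'_w\times\{w\}.$$
Lemma~\ref{l:sets} applies to these sets and gives \eqref{eq:hall}. So $(S_1,S_2)$ is a Hall pair for $\Omega$. By Lemma~\ref{l:hall}(b) and (c), it is a Hall pair for $D\wr C_q$, and then for $N\wr C_q$.
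\end{proof}

\subsection{Proofs of Theorems~\ref{t:main} and~\ref{t:wreath}}

\begin{proof}[Proof of Theorem~\ref{t:wreath}]
Let $N$ be the group from \S~\ref{sec:N}. By Lemma~\ref{l:N} it is residually-$p$, has property $(T)$ and lies in $\Fin_m$. Every finite power $N^k$ also lies in $\Fin_m$, since a subgroup of $N^k$ embeds in the product of its projections.

(a) Take $q=1$ and $s=s'=m+2$. Proposition~\ref{p:upper} and Lemma~\ref{l:hall} give $\calT(N^k)\leq\calT(N)\leq2m+4$. Proposition~\ref{p:lower}(a), with $G=K=N^k$, gives the reverse inequality.

(b) The upper bound is Proposition~\ref{p:upper} with $s'=s$. The lower bound is Proposition~\ref{p:lower}(a) with $K=N^q$.

(c) The upper bound is Proposition~\ref{p:upper} with $s'=s+1$, which applies because $q=s+s'-2$. The lower bound is Proposition~\ref{p:lower}(b) with $K=N^q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
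Given $n\geq6$, put
$$s=\lfloor n/2\rfloor,\qquad q=n-2,\qquad m=(s-2)q.$$
Let $N$ be given by Theorem~\ref{t:wreath} for this $m$ and any prime, and let $G=N\wr C_q$. If $n$ is even, then $q=2s-2$, and $\calT(G)=n$ by Theorem~\ref{t:wreath}(b). If $n$ is odd, then $q=2s-1$, and $\calT(G)=n$ by Theorem~\ref{t:wreath}(c). The group $G$ is residually finite, torsion and has property $(T)$, because the same is true of its finite index subgroup $N^q$.

For the last assertion, the value $4$ is attained by the free group of rank $2$, and the value $5$ by Theorem~\ref{t:egs}(i). Torsion groups have Tarski number at least $6$, by \cite{CSGH} or by Proposition~\ref{p:lower}(a) with $s=3$ and $q=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
(i) Combine Theorem~\ref{t:wreath}(a) with Theorem~\ref{t:egs}(iv).

(ii) Propositions~\ref{p:lower}(a) and~\ref{p:upper}, with $q=1$, show that $N$ has half number $m+2$. The free group of rank $2$ has half number $2$.

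(iii) The supremum is at most $q$ by Theorem~\ref{t:egs}(v). For large $s$ take $m=(s-2)q$, $G=N\wr C_q$ and $H=N^q$. By Theorem~\ref{t:wreath}(a) and (b),
$$\frac{\calT(H)-2}{\calT(G)-2}=\frac{(s-2)q+1}{s-1},$$
which tends to $q$ as $s\to\infty$.

(iv) In the proof of Theorem~\ref{t:main}, the finitely generated group $G$ is quasi-isometric to its finite index subgroup $N^q$, and $\calT(N^q)=2m+4\geq2n>n$.
\end{proof}

\subsection{Open questions}

By the proof of Proposition~\ref{p:lower}(a), our group with Tarski number $n$ needs at least $\lfloor n/2\rfloor-1$ generators. Thus Theorem~\ref{t:main} does not answer the following question, which is suggested by Theorem~\ref{t:egs}(ii).

\begin{Problem}
Is every integer $n\geq4$ the Tarski number of a $2$-generated group?
\end{Problem}

Ozawa observed that a group all of whose $m$-generated subgroups are amenable has Tarski number at least $m+3$ (see \cite[\S~4.1]{EGS}). By Theorem~\ref{t:wreath}(a), the least Tarski number in this class is at most $2m+4$. The exact value, asked for in \cite[\S~5.3]{EGS}, is not determined here.

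\begin{Problem}
For $m\geq2$, is there a group with Tarski number $m+3$ in which every $m$-generated subgroup is amenable?
\end{Problem}

\end{document}
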